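\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{known}[equation]{Known results}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\tA}{\tilde A}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Var}{Var}

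\title{The corrected Durfee inequality\\ in large embedding dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Durfee's inequality between the geometric genus $p_g$ and the Milnor number $\mu$ fails for complete intersections that are not hypersurfaces. Kerner and N\'emethi conjectured a sharp replacement $C_{n,r}\,p_g\le\mu$ in dimension $n\ge3$ and codimension $r$.

We prove this conjecture for all but finitely many pairs $(n,r)$, with no hypothesis on the isolated complete intersection singularity. In particular, it holds in every codimension once the dimension is large. The proof studies the Frobenius power of the adjoint ideal.
\end{abstract}
\maketitle

\section{Introduction}

{\bf The corrected Durfee conjecture.}
Let $(X,0)\subset(\C^N,0)$ be an isolated complete intersection singularity (ICIS) of dimension $n$ and codimension $r=N-n$. Its {\it geometric genus} is $p_g=h^{n-1}(\cO_Y)$, where $Y\to X$ is a resolution. Its {\it Milnor number} $\mu$ is the middle Betti number of a smoothing. We write $\nu$ for the multiplicity, and $\mu'$, $\mu''$ for the Milnor numbers of general linear sections of codimension $1$ and $2$.

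For surfaces Durfee \cite{Durfee} proposed that $6p_g\le\mu$. Kerner and N\'emethi \cite{KN1,KN2} showed that this, and its analog $(n+1)!\,p_g\le\mu$, fail for every $r\ge2$. They put forward the following correction.

\vspace{2mm}
\noindent{\bf Corrected inequality}: If $n\ge3$, then $C_{n,r}\,p_g\le\mu$, where
$$C_{n,r}=\binom{N-1}{n}\frac{N!}{r!\,S(N,r)}$$
and $S(N,r)$ is the Stirling number of the second kind.
\vspace{2mm}

These constants decrease from $C_{n,1}=(n+1)!$ to the limit $2^n$. Cones over complete intersections of large degree show that none of them can be increased.

\begin{known}
The corrected inequality was proved in these cases:

homogeneous ICIS, Kerner--N\'emethi \cite{KN2};

certain Newton non-degenerate ICIS with large diagrams, Kerner--N\'emethi \cite{KN3};

weighted homogeneous hypersurfaces, Yau--Zhang \cite{YZ};

all hypersurfaces, in the recent preprint of Liu--Yau--Zhang \cite{LYZ}.

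\noindent The last paper also reports on related work of Du and on surfaces in $\C^3$. For surfaces the problem is tied to the negativity of the signature. Koll\'ar--N\'emethi \cite{KoN} proved this for hypersurfaces and Enokizono \cite{En} for all ICIS.
\end{known}

\begin{theorem}\label{main}
There is an absolute constant $N_0$ such that every ICIS of dimension $n\ge3$ and embedding dimension $n+r\ge N_0$ satisfies
$$C_{n,r}\,p_g<\mu .$$
\end{theorem}

Thus the conjecture holds in every codimension when $n\ge N_0$, and only finitely many pairs $(n,r)$ are left. We do not settle those pairs, and we have not computed $N_0$.

The first step is the bound $C_{n,r}\,p_g\le\mu+\mu'$, valid for all $n\ge3$ and all $r$ (Proposition \ref{first}). Most of the work goes into removing $\mu'$, which need not be small.

\begin{example}
If $X$ is cut out by general forms of degree $d+1$, then
$$\mu+\mu'=\tbinom{N-1}{n}\nu d^n,\qquad \mu'+\mu''=\tbinom{N-2}{n-1}\nu d^{n-1}.$$
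So $\mu'/(\mu+\mu')$ has the order of $n/(Nd)$. For $n$ quadrics in $\C^{2n}$ it exceeds $1/4$.
\end{example}

We attach such a number $d$ to every ICIS. When $Nd/n$ is small, Section \ref{s:small} shows that $C_{n,r}\,p_g$ is at most about a quarter of $\mu+\mu'$. Otherwise, Section \ref{s:gen} improves the first bound by dividing by powers of a general linear form. The Appendix contains the facts about convex functions that we need.

For hypersurfaces, differential operators and the Cartier operator in large characteristic are used in \cite{LYZ}, where an earlier Frobenius count is credited to Du. As in \cite{KoN} and its appendix by de Fernex, we need an upper bound for the colength of a product of ideals. Lemma \ref{jensen} is a convex-function analog of the combinatorial inequality of \cite{KN2}, and the volume estimate in Lemma \ref{weights} is of the kind found in \cite{dFM}.

\section{Colengths of the Jacobian module}\label{s:jac}

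Assume $n\ge3$ and set $m=n-1$. Let $R$ be the local ring of $\mathbb A^N$ at $0$. By finite determinacy we may take $X$ to have local ring $A=R/I$, where $I$ is generated by polynomials $f_1,\dots,f_r\in\m^2$. The linear coordinates $x_j$ and the basis $f_i$ are chosen very general. Put $X'=X\cap\{x_1=0\}$ and $A'=A/x_1A$. Both $A$ and $A'$ are normal domains. Length is denoted by $\ell$, and $|u|=\sum u_i$.

Let $B=A[y_1,\dots,y_r]$, graded by the degree in $y$, and $\xi_j=\sum_iy_i\,\partial_jf_i$. Let $M\subset B_1$ be the $A$-module generated by $\xi_2,\dots,\xi_N$, and $M'$ its image in $B'=A'[y]$. By the theorems of Buchsbaum--Rim and L\^e--Greuel (see \cite{Ga,GK}), these modules have multiplicities
$$\delta=\mu+\mu'\qquad\text{and}\qquad\delta'=\mu'+\mu''.$$
That is, $\ell(B_k/M^k)\sim\delta k^{N-1}/(N-1)!$ and $\ell(B'_k/M'^k)\sim\delta'k^{N-2}/(N-2)!$. Likewise, the restriction of $M'$ to a general linear curve section $X_1$ has multiplicity $\mu(X_1)+\nu-1$.

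The polar curve $\Xi$ of $(f_r,x_1)$ on $\{f_1=\dots=f_{r-1}=0\}$ is transversal to $x_1=0$ \cite{Te}. As $f_r\in\m^2$, the L\^e--Greuel formula gives
\begin{equation}\label{half}
\delta=(\Xi\cdot f_r)\ge2(\Xi\cdot x_1)\ge2\mu'.
\end{equation}

We use the normalizations
$$\alpha=\frac{(r-1)!\,\delta}{(N-1)!},\quad \alpha'=\frac{(r-1)!\,\delta'}{(N-2)!},\quad \theta=\frac{\alpha'}{N-1},\quad d=\Bigl(\frac{m!\,\alpha'}{\nu}\Bigr)^{1/m},$$
and we write $\rho=N/n$, $\lambda=\log N$. Since $M\subset\m B_1$, we have $d\ge1$. Set $\sigma_j=\int_{[0,1]^r}|u|^jdu$ and $\kappa=\sigma_n/\sigma_m$. From $\sigma_n=S(N,r)/\binom Nr$ we get
\begin{equation}\label{const}
\delta/C_{n,r}=\sigma_n\alpha,\qquad \delta'/C_{n,r}=\sigma_n\theta .
\end{equation}

Let $\Delta=\{u\in\mathbb R_{\ge0}^r:|u|=1\}$ and $\hat u=u/|u|$. Let $\mathsf P_j$ be the probability measure on $\Delta$ with density proportional to $(\max_iu_i)^{-j}$. Means with respect to $\mathsf P_j$ are written $\av{\cdot}_j$, and $\av\cdot=\av\cdot_0$. If $\Psi$ is homogeneous of degree $j$, then $\int_{[0,1]^r}\Psi=\sigma_j\av\Psi_{r+j}$.

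\medskip
{\bf The resolution.}
Choose a log resolution $Y\to X$, an isomorphism outside $0$, on which $\m$ and the ideals of minors of the Jacobian matrix are invertible. Then $M$ generates a locally free sheaf $\cE\subset\bigoplus\cO_Yy_i$, and the annihilator $\mathcal Z$ of the quotient is invertible. The strict transform $Y'$ of $X'$ is smooth and transversal to the exceptional divisor.

The letter $v$ denotes the valuation of an exceptional prime divisor of $Y$. Put $e_v=v(\m)=v(x_1)$ and $z_v=v(\mathcal Z)\ge e_v$. Let $k_v+1$ be the order of the pole of the residue form $\omega_0$ that generates $\omega_X$. By duality,
$$p_g=\ell(A/J),\qquad\text{where}\quad J=\{h\in A: v(h)>k_v\text{ for all }v\}.$$
Fix an integer $c$ with $ce_v>k_v$ for all $v$ and $\m^cB_1\subset M$. By finiteness of integral closure we may also assume that $\m^cH^0(Y,\cE^k)\subset M^k$ and $\m^cH^0(Y',\cE^k)\subset M'^k$ for all $k$.

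Order the monomials $y^u$ reverse lexicographically, so that $y_1^b$ divides a form if it divides its leading monomial. As the basis is general, $hy_1\in\cE$ holds only for $h\in\mathcal Z$, at the generic point of any exceptional divisor of $Y$ or $Y'$. At such a point the Gauss lemma gives
\begin{equation}\label{gauss}
y_1^bP\in\cE^{k+b}\ \Longrightarrow\ P\in\mathcal Z^b\cE^k .
\end{equation}
Let $\fz_j=H^0(Y,\mathcal Z^j)$. By (\ref{gauss}), an element of $M^k$ with leading monomial $y^u$ has its leading coefficient in $\fz_{u_1}$. Now $\sum_{|u|=k}u_1^n/n!\sim k^{N-1}/(N-1)!$, and volume equals asymptotic multiplicity for graded families \cite{Cu}. Hence we can fix $j_0$ such that $\fz=\fz_{j_0}$ satisfies
\begin{equation}\label{ez}
e(\fz)\le2\delta j_0^n,\qquad e(\fz A')\le 2\delta j_0^{m}.
\end{equation}
The second inequality follows from the first, since $\fz\subset\overline{\m^{j_0}}$ and $x_1$ is general.

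\medskip
{\bf Initial ideals.}
Let $W\subset B_k$ be a submodule of finite colength. Consider the image of $W:x_1^t$ in $B'_k$, and let $W_{u,t}\subset A'$ be its ideal of leading coefficients at $y^u$. Then $W_u=\bigoplus_tW_{u,t}x_1^t$ is an ideal of $\tA=A'[x_1]$, which we localize at the origin. We have
$$\ell(B_k/W)=\textstyle\sum_u\ell(\tA/W_u),\quad (W:x_1^t)_u=W_u:x_1^t,\quad W_uW'_{u'}\subset(WW')_{u+u'}.$$
For $W=M^{|u|}$ we denote these ideals by $\fa_{u,t}$ and $\fa_u$.

The $\fa_{u,t}$ form a multigraded family. By \cite{Cu} the limit
$$w(u,t)=\lim_k\ell(A'/\fa_{ku,kt})/k^m=\lim_k e(\fa_{ku,kt})/(m!\,k^m)$$
exists on rational rays. Minkowski's inequality for multiplicities \cite[Ch.~17]{SH} shows that $w^{1/m}$ is convex and homogeneous of degree $1$. Comparison with nearby rational rays makes the convergence locally uniform where all coordinates are positive, and similarly on $t=0$. The function $w$ decreases in $t$ and vanishes for $t\ge c|u|$. Put
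$$V_\tau(u)=\int_0^\tau w(u,t)\,dt,\qquad\phi=V_\infty .$$
Then $\av\phi=\alpha$ and $\av{w(\cdot,0)}=\alpha'$. The functions $\sqrt{V_\tau}$, $\phi-V_\tau$ and $\phi$ are convex in $u$, and $V_\tau$ is concave in $\tau$.

The same construction applies to any graded family $M'^k\subset W_k\subset B'_k$. It gives a function $w_W$ on $\Delta$ with $\ell(B'_k/W_k)\sim\av{w_W}k^{N-2}/(r-1)!$. If $\m^c\fc^{\lceil\beta k\rceil}W_k\subset M'^k$ for an $\m$-primary ideal $\fc$, then Minkowski's inequalities give
\begin{equation}\label{colon}
\av{w_W}^{1/m}\ge\alpha'^{1/m}-\beta\,(e(\fc)/m!)^{1/m}.
\end{equation}
Since $\m^{t+c}(M^k:x_1^t)\subset M^k$, we get in particular
\begin{equation}\label{decay}
\av{w(\cdot,t)}\ge\alpha'(1-t/d)^m\qquad(0\le t\le d).
\end{equation}
Hence $\alpha\ge\alpha'd/n\ge\theta$, that is, $\delta\ge\delta'$.

\medskip
{\bf Reduction modulo $p$.}
We spread our data out over a finitely generated subring of $\C$. We then pass to a sequence of geometric closed fibers which eventually lies over any given dense open set. Their characteristic $p$ tends to infinity, while $X$ stays fixed. The colengths and Hilbert--Samuel functions of fixed ideals are eventually preserved. We keep the same notation for the fibers and omit integer parts.

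\begin{lemma}\label{BM}
Let $\mathcal A$ be $A'$ or $\tA$, of dimension $h$. For ideals $\fb,\fc$ containing $\m^{O(p)}$,
$$\ell(\mathcal A/\fb\fc)^{1/h}\le\ell(\mathcal A/\fb)^{1/h}+\ell(\mathcal A/\fc)^{1/h}+o(p).$$
\end{lemma}
\begin{proof}
For Hilbert--Kunz multiplicities in an excellent local domain this holds with no error term \cite[Thm.~1.4]{HJ}. Choose a Noether normalization $\mathcal S$ of the completion of $\mathcal A$, with discriminant $g\ne0$, coming from characteristic $0$. After completing, $g\mathcal A^{1/p^i}\subset\mathcal A\otimes_{\mathcal S}\mathcal S^{1/p^i}\subset\mathcal A^{1/p^i}$ by \cite[\S6]{HH}, and the middle module is free of rank $p^{ih}$. So $|e_{HK}(\fb)-\ell(\mathcal A/\fb)|$ is at most the multiplicity of an ideal generated by $g$ and the $O(p)$-th powers of $h-1$ fixed parameters. This is $O(p^{h-1})$. The same applies to $\fc$ and $\fb\fc$.
\end{proof}

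For every $\varepsilon>0$, the ideal $\fa_{pu,pt}$ contains $\m^{\varepsilon p}$ times a power of a fixed ideal on a nearby rational ray. Therefore, if all $u_i>0$, in characteristic $p$ we have
\begin{equation}\label{upper}
\ell(A'/\fa_{pu,pt})\le p^m\bigl(w(u,t)+o(1)\bigr).
\end{equation}
The left side is $O(p^m)$ uniformly on bounded sets, so (\ref{upper}) may be integrated.

\section{The Frobenius power of the adjoint ideal}\label{s:frob}

In any characteristic, set
$$\cH=R[y]\Big/\sum_i(f_i-\partial/\partial y_i)R[y].$$
Let $O_k\subset\cH$ be the image of the polynomials of degree $\le k$. The operators $f_i-\partial/\partial y_i$ commute and their symbols form a regular sequence, so $\gr^O\cH=B$. For a submodule $Z\subset\cH$, write $\gr_kZ\subset B_k$ for its symbols of degree $k$.

The commuting operators $\nabla_j=\partial_j-\xi_j$ act on $\cH$. Put $\cD_kZ=\sum\nabla^aZ$, summed over $|a|\le k$ with $a_1=0$, and $F_k=\cD_kO_0$.

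\begin{lemma}\label{strict}
For $j\le k$ one has $F_k\cap O_j=F_j$ and $\gr_jF_k=M^j$.
\end{lemma}
\begin{proof}
There are surjections $A[\zeta_2,\dots,\zeta_N]\to\bigoplus F_k/F_{k-1}\to\bigoplus M^k$. The first one kills the linear relations among the $\xi_j$, because $F_0=O_0$. So it suffices to show that the kernel of the composite is generated by linear forms.

Append the row $(\zeta_j)$ to the matrix $(\partial_jf_i)_{j\ge2}$. The maximal minors of the result are linear relations, and they generate the kernel away from $\m$. Their ideal has the maximal possible height $n-1$, so it is unmixed. Since $\m A[\zeta]$ has height $n$, this ideal is the whole kernel.
\end{proof}

In characteristic $p$, let $T=R/I^{[p]}$. The formula
$$y^u\mapsto\textstyle\prod_iu_i!\,f_i^{\,p-1-u_i}\qquad(\text{zero if some }u_i\ge p)$$
defines an $R$-linear surjection $\cH\to T$ that turns $\nabla_j$ into $\partial_j$. Write $h\in R$ as $\sum x^ah_a^p$ with $0\le a_j<p$, and set $\Phi(h)=h_{(p-1,\dots,p-1)}$. This induces maps $\Phi:\cH\to T\to A$ which kill derivatives.

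On $O_0=A$ the map $\Phi$ is the Cartier operator of $\omega_X=A\omega_0$, since that operator commutes with residues. The Cartier operator preserves logarithmic forms. Hence, for $h$ in the fraction field $K$ of $O_0$,
\begin{equation}\label{cartier}
v(\Phi(h))-k_v\ge(v(h)-k_v)/p .
\end{equation}

For an ideal $\fb\subset A$ of finite colength, put $G(\fb)=\{\omega\in\cH:\Phi(R\omega)\subset\fb\}$. This is the inverse image of the Frobenius power $\fb^{[p]}\subset T$. It has colength $p^N\ell(A/\fb)$, it is stable under the $\nabla_j$, and its symbols contain every $y_i^p$. So only exponents in the cube $[0,p)^r$ contribute to its colength. We write $G=G(J)$. By (\ref{cartier}), $\m^cO_0\subset G$.

\begin{proposition}\label{first}
Let $q=\ell(A/(J,x_1))$ and $\hat q=q/(\sigma_m\alpha')$. Then $\hat q\le1$ and
\begin{enumerate}
\item $p_g\le\sigma_n\av\phi_N\le\sigma_n\alpha=(\mu+\mu')/C_{n,r}$;
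\item $p_g\le\sigma_n\alpha-\sigma_m\alpha'\bigl(\frac m2\hat q-\frac m6\hat q^{\,1-1/m}\bigr)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\gr_kG\supset\m^cM^k$. Summing (\ref{upper}) over the cube and using Lemma \ref{jensen} gives (1). The same argument for $Q'=\cH/(G+x_1\cH)$, which has length $p^{N-1}q$, gives $\hat q\le1$.

For (2) we identify $O_k,F_k,G$ with their images in $T$. Let $\Lambda=\sum x_1^kF_k$ and $\Lambda^+=\sum x_1^kO_k$. Filtering by $k$, we get
\begin{equation}\label{crude}
\ell(\Lambda^+/\Lambda)\le\sum_k\ell\bigl(O_k/(O_{k-1}+F_k)\bigr)\le p^N(\sigma_n\alpha+o(1)).
\end{equation}
Now filter by the $\Lambda^+\cap x_1^iT$ instead. After division by $x_1^i$, the $i$-th quotient maps to $T_i=T/((\Lambda:x_1^i)+G+x_1T)$, and its image contains that of $O_i$. Since $T_i$ is a quotient of $Q'$,
\begin{equation}\label{twofilt}
\ell(\Lambda^+/\Lambda)\ge\sum_{i\ge0}\ell(T_i)-\sum_{i\ge0}\ell(Q'/O_i).
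\end{equation}

{\it The first sum.} Put $J(t)=\{h:v(h)>k_v+te_v\text{ for all }v\}$, so that $J(t):x_1=J(t-1)$. If $|a|\le k$ and $a_1=0$, integration by parts gives
$$\Phi(x^bx_1^{k+c}\nabla^ah)=\pm\Phi\bigl(x_1^{k+c}\partial^a(x^b)h\bigr)\qquad(h\in O_0).$$
By (\ref{cartier}) it follows that $\Phi(x^bx_1^c\Lambda)\subset J(|b|/p)$ for every $b$.

Let $h=\sum x^ah_a^p\in\Lambda:x_1^i$. Fix $a$ with $a_1=0$, and put $b_j=p-1-a_j$ for $j\ge2$ and $\beta=\sum_{j\ge2}b_j$. Choose $b_1,t\ge0$ with $b_1+i+c=tp+p-1$. Then $\Phi(x^bx_1^{i+c}h)=x_1^th_a$, so $h_a\in J((\beta+p-1-i-c)/p)$. In particular
$$h_a\in J:x_1^{j},\qquad j=\max\{0,\lfloor(i+c-\beta)/p\rfloor\}.$$
Thus $\ell(T_i)\ge\sum_a\ell\bigl(A/(J:x_1^j,\,x_1)\bigr)$. For fixed $a$, the sum over $i$ is at least $(\beta-c)q+p\,p_g$. The mean value of $\beta$ is $(N-1)(p-1)/2$. Hence
$$\sum_i\ell(T_i)\ge p^N\bigl(p_g+\tfrac{N-1}2q-o(1)\bigr).$$

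{\it The second sum.} Let $\fb_u\subset A'$ be the leading coefficient ideals of the symbols of the image of $G$ in $\cH/x_1\cH$. Put $\eta(u)=p^{-m}\ell(A'/\fb_{pu})$ on $[0,1)^r$. Then $\int\eta=q$, and the second sum is $p^N(\int|u|\eta+o(1))$.

Let $\chi(u)=(u_i(1-u_i))_i$. Since $\fb_u\fa_{u',0}\subset\fb_{u+u'}$, Lemma \ref{BM} gives
$$\eta(u+\varepsilon\chi(u))^{1/m}\le\eta(u)^{1/m}+\varepsilon\,w(\chi(u),0)^{1/m}+o(1).$$
The map $u\mapsto u+\varepsilon\chi(u)$ is a diffeomorphism of the cube with Jacobian $1+\varepsilon(r-2|u|)+O(\varepsilon^2)$. Change variables in $\int\eta$, apply H\"older's inequality, and let first $p\to\infty$ and then $\varepsilon\to0$. The result is
$$\limsup\int(2|u|-r)\,\eta\le m\,q^{1-1/m}\Bigl(\int w(\chi(u),0)\,du\Bigr)^{1/m}.$$
By (\ref{cx}) and Lemma \ref{jensen}, the last integral is at most $3^{-m}\sigma_m\alpha'$. Inserting both estimates in (\ref{twofilt}) proves (2).
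\end{proof}

We also need to control the lower order terms of elements of $\cH$.

\begin{lemma}\label{split}
Let $\cO\subset K$ be a local ring dominating a local ring of $Y$, and let $z$ generate $\mathcal Z\cO$. There is an additive map $\Pi:\cH\to\cO[1/z][y]$ which commutes with $x_1$ and preserves degrees and symbols, such that the degree $j$ part of $\Pi(\cD_iO_t)$ lies in $z^{j-i-2t}\cE^j$.

In characteristic $p$, every $\omega\in O_t$ satisfies $v(\Phi(\omega))\ge k_v-(2tz_v+k_v)/p$.
\end{lemma}
\begin{proof}
Choose $r$ of the $\xi_2,\dots,\xi_N$ that form a basis $\eta$ of $\cE$ over $\cO$. Let $\mathsf J$ be the corresponding block of the Jacobian matrix, so $z\mathsf J^{-1}$ has entries in $\cO$. Displace the corresponding coordinates by $zW$. Then $f(x+zW)=z\mathsf J(W+\cdots)$, where the higher terms have coefficients in $\cO$.

Since $\partial_y=z\mathsf J\,\partial_{z\eta}$, the equation $f(x+zW)=\partial_y$ has a solution $W\in\cO[[\partial_{z\eta}]]^r$ without constant term. Put $\Pi(hy^u)=h(x+zW)\,y^u$. This kills the relations of $\cH$.

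An element of $\cD_iO_t$ is a sum of terms $h\xi^ay^u$ with $|a|+2|u|\le i+2t$. Both $z^2y_l$ and $z\xi_l(x+zW)$ are linear forms in $z\eta$ with coefficients in $\cO[[W]]$, and these coefficients preserve $\cO[z\eta]$. So $\Pi(\cD_iO_t)\subset z^{-i-2t}\cO[z\eta]$, which is the first claim.

For the second, let $\cO$ be the ring of $v$ and localize at $I$. The isomorphism $R_I/I^{[p]}\cong K[W]/(W_1^p,\dots,W_r^p)$ makes $\cH_I$ a $K$-vector space. The chosen $\nabla_j$ are $K$-linear, and $\Pi$ is a $K$-linear isomorphism onto $K[y]$. The elements $\Pi(z^{|a|}\nabla^a1)=(-z\eta)^a+\cdots$ form a basis of $\cO[z\eta]$. Hence $\omega=\sum\nabla^ah_a$ with $h_a\in K$ and $v(h_0)\ge-2tz_v$. Now $\Phi(\omega)=\Phi(h_0)$, and (\ref{cartier}) applies.
\end{proof}

\section{Inequalities in the case of small multiplicity}\label{s:small}

In this section $n$ is large and $C$ denotes absolute constants. Put
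$$t_0=\lfloor n/12\rfloor,\qquad D=(N\delta'e^r)^{1/(t_0-1)}.$$

\begin{lemma}\label{Dbound}
$D\le(Cd)^{C\rho}$.
\end{lemma}
\begin{proof}
Since $\delta'=\binom{N-2}m\nu d^m$, it suffices to show that $\nu\le(Cd)^r$. On a very general curve section $X_1$, Teissier's inequality gives $\ell(\cO_{X_1}/\fa_{u,0})\le e(\fa_{u,0})^{1/m}\nu^{1-1/m}$. Summing over $u$ yields $\mu(X_1)+\nu-1\le r\nu d$. So the delta invariant of $X_1$, which is at most $\mu(X_1)$, is at most $r\nu d$.

The ideal $\m^s$ has colength $s\nu$ in the normalization of $X_1$, and colength at most $s\binom{s+r}r$ in $\cO_{X_1}$. Taking $s=\lceil2rd\rceil$ gives $\nu\le2\binom{s+r}r$.
\end{proof}

Fix $v$. \'Etale locally at the generic point of its divisor, we choose coordinates $\pi_1,\dots,\pi_n$ and integers $a_1\le\dots\le a_n$ as follows. Put $a_1=e_v$ and $\pi_1=x_1^{1/e_v}$.

Given $\pi_1,\dots,\pi_{j-1}$, complete them to a coordinate system and expand the $x_i$ in powers of $\pi_1$. Let $a_j$ be the first exponent at which some coefficient, say of $x_{i_j}$, is not algebraic over $\C(\pi_2,\dots,\pi_{j-1})$. Define $\pi_j$ by
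$$x_{i_j}=(\text{the terms of order}<a_j)+\pi_1^{a_j}\pi_j .$$
In the final coordinates, $v(\partial x_i/\partial\pi_j)\ge a_j$ for all $i$ and all $j\ge2$. Moreover, $x_{i_j}$ depends only on $\pi_1,\dots,\pi_j$.

\begin{lemma}\label{weights}
If $k_v\ge0$, then $a_{t_0}\ge z_v/D$.
\end{lemma}
\begin{proof}
Work at a general point of the divisor, with local parameters $\pi_1$ and $\eta_j=\pi_j-\text{const}$ for $j\ge2$. By the triangular form above, the $\C[[\pi_1]]$-algebra generated by $A$ contains elements $\pi_1^{a_j}\eta_j+O(\eta^2)$. Give these elements weight $a_j$, and $\pi_1$ weight $1$. Their monomials of weight $<s$ are independent modulo $\pi_1^s$. As $\C[[\pi_1]]$ has rank $a_1$ over $\C[[x_1]]$,
$$\ell(A/\{v\ge s\})\ge s^n/(n!\,a_1\cdots a_n).$$

Let $W_k\subset B_k$ consist of the forms that lie in $\cE^k$ at $v$. By (\ref{gauss}), its colength is asymptotically at least $\prod_j(z_v/a_j)\cdot k^{N-1}/(N-1)!$. On the other hand $W_k\supset M^k+x_1^{\lceil kz_v/a_1\rceil}B_k$, so the colength is at most $\lceil kz_v/a_1\rceil\,\ell(B'_k/M'^k)$. Hence $\prod_{j\ge2}(z_v/a_j)\le N\delta'$.

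Some maximal minor of the Jacobian matrix has order at most $rz_v$. Up to sign, $\omega_0$ is the quotient of a wedge of $n$ of the $dx_i$ by this minor. So $-k_v\ge\sum a_j-rz_v$. For $k_v\ge0$ this gives $\prod_{j>t_0}(a_j/z_v)\le e^r$. Therefore $(z_v/a_{t_0})^{t_0-1}\le N\delta'e^r$.
\end{proof}

\begin{proposition}\label{gap}
Assume that $\rho\le\lambda^3$ and $N$ is large. Set $s=\min\{n^{1/3},\,n/(13D)\}$. Then
$$p_g\le q+\sigma_n\alpha\Bigl(1+3e^{-\sqrt n}-\frac{3s}{4(s+5\rho)}\Bigr).$$
\end{proposition}
\begin{proof}
We may assume that some $k_v\ge0$. For real $t$ put
$$J_t=\{h\in A:v(h)>k_v+tz_v\text{ whenever }k_v\ge0\},\qquad L(t)=\ell(A/J_t).$$
Thus $L(0)=p_g$. We bound $L(-5\rho)$ and $L(s)$ in characteristic $p$, and then interpolate.

\smallskip
{\it Step 1: $L(-5\rho)\le\sigma_n\alpha/4$.} By Lemma \ref{split}, $G(J_{-5\rho})$ contains $O_{2\rho p}$. So its symbols contain $M^{k-2\rho p}B_{2\rho p}$. By (\ref{upper}),
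$$L(-5\rho)\le\int_{[0,1]^r}(1-2\rho/|u|)_+^n\,\phi(u)\,du\le e^{-2}\sigma_n\alpha .$$

{\it Step 2: a valuation estimate.} Let $F=(f_1\cdots f_r)^{p-1}$. We claim that, for $p\gg0$,
\begin{equation}\label{deriv}
v(\partial^aF|_X)>p\,(k_v+sz_v)\quad\text{if }k_v\ge0\text{ and }|a|\le(N-\tfrac{3n}{16})\,p .
\end{equation}
We may assume that all entries of $a$ are less than $p$. Let $b=(p-1,\dots,p-1)-a$. For $h\in R$, the element $\Phi(h)^p$ is the Taylor coefficient of $h$ of order $(p-1,\dots,p-1)$. Therefore
$$\partial^aF/a!=\textstyle\sum_{b'\le b}\binom b{b'}(-x)^{b-b'}\Phi(x^{b'}F)^p .$$
Write $\omega_0=\varphi\,d\pi_1\cdots d\pi_n$ and compute the Cartier operator in the coordinates $\pi$. Then $(\partial^aF/a!)|_X$ is the coefficient of $(\eta_1\cdots\eta_n)^{p-1}$ in
$$\pi_1^{1-p}\,\varphi(\pi)^{-p}\,\varphi(\pi^*)\,\bigl(x(\pi^*)-x(\pi)\bigr)^b,$$
where $\pi^*=(\pi_1+\pi_1\eta_1,\ \pi_2+\eta_2,\dots,\pi_n+\eta_n)$ and $\eta_j^p=0$.

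As $v(\varphi)=-k_v-1$, the product of the first three factors has order at least $(p-1)k_v$. Each $x_i(\pi^*)-x_i(\pi)$ lies in the ideal generated by the $\pi_1^{a_j}\eta_j$, where the $a_j$ are the integers of Lemma \ref{weights}. Also $|b|\ge\lfloor n/6\rfloor(p-1)$. So the last factor has order at least
$$(p-1)(a_1+\dots+a_{\lfloor n/6\rfloor})\ge(p-1)\,nz_v/(12D).$$
This proves (\ref{deriv}).

\smallskip
{\it Step 3: $L(s)\le(1+3e^{-\sqrt n})\sigma_n\alpha$.} Work in $T$. Put $\iota=r/2+n/4$ and $G_s=G(J_s)$. Suppose that
$$h=\textstyle\sum x^ah_a^p\in F_{\iota p}+G_s,\qquad\text{with all }|a|\le(N/2+n/16)\,p .$$
Then every $h_a$ lies in $J_s$. Otherwise, take $|a|$ maximal with $h_a\notin J_s$ and apply $\partial^a$. Modulo $G_s$, this expresses $h_a^p$ through derivatives of $F$ of order at most $(N-3n/16)p$. Restricting to $X$ contradicts (\ref{deriv}).

By Hoeffding's inequality, the exponents $a$ allowed here form a proportion at least $1-e^{-n/(128\rho)}-o(1)$ of all exponents. Hence
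$$(1-e^{-\sqrt n})\,p^NL(s)\le\ell(O_{\iota p}/F_{\iota p})+\ell\bigl(T/(O_{\iota p}+G_s)\bigr).$$
The first term on the right is bounded by the middle term of (\ref{crude}).

For the second term, note that $\gr_kG_s\supset\m^c\fz^{\lceil sp/j_0\rceil}M^k$ by (\ref{cartier}), and that $2\delta/n!\le(6\rho)^n\alpha$. By (\ref{ez}) and Lemma \ref{BM}, this term is asymptotically at most $p^N$ times
$$\int_{|u|>\iota}\bigl(\phi(u)^{1/n}+6s\rho\,\alpha^{1/n}\bigr)^ndu\ \le\ \alpha\,e^{24s\rho}\int_{|u|>\iota}|u|^ndu .$$
Here the integrals are over the cube, and we used $\iota\ge n/4$, Minkowski's inequality and Lemma \ref{jensen}. With $l=\lfloor n/5\rfloor$, (\ref{moments}) bounds the last integral by $\sigma_{n+l}/\iota^l\le\sigma_n(1-\frac1{10\rho})^l$. Since $s\le n^{1/3}$, the whole expression is at most $e^{-\sqrt n}\sigma_n\alpha$.

\smallskip
{\it Step 4: convexity.} Return to characteristic $0$. Let $Z\subset\hat A$ be a finite free $\C[[x_1]]$-module that maps onto $A/J_s$. For $t\le s$, the function
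$$\operatorname{ht}_t(h)=\max_{k_v\ge0}\,(k_v+tz_v-v(h))/e_v$$
is the logarithm of a non-archimedean norm on $Z[1/x_1]$. Choose a basis of $Z$ orthogonal for this norm, and let $h_i$ be the heights of its elements. Then $L(t)=\sum_{h_i\ge0}(\lfloor h_i\rfloor+1)$. Put $L^\circ(t)=\sum_{h_i\ge0}h_i$, so that $L^\circ\le L$ and $p_g\le L^\circ(0)+q$.

The number $L^\circ(t)$ is the largest logarithmic norm of an exterior product of elements of $Z$. To compute such a norm, embed $Z[1/x_1]$ diagonally in a sum of copies of itself, one for each $v$, and use a $v$-orthogonal basis in each copy. The result is a maximum of affine functions of $t$. So $L^\circ$ is convex, and Steps 1 and 3 give the required bound for $L^\circ(0)$.
\end{proof}

\section{The general case}\label{s:gen}

Suppose that Theorem \ref{main} is false. Then there is a sequence of singularities with $N\to\infty$ and $C_{n,r}\,p_g\ge\mu$. From now on, asymptotic notation refers to this sequence, and we pass to subsequences freely. Limits in $k$ or $p$ are always taken first.

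By (\ref{const}),
\begin{equation}\label{counter}
p_g\ge\sigma_n\alpha\,(1-\mu'/\delta)\ge\sigma_n(\alpha-\theta).
\end{equation}
Proposition \ref{first}(1) gives $\av\phi-\av\phi_N\le\theta$. Applying Lemma \ref{jensen} to $\phi-V_\tau$, we get
\begin{equation}\label{slack}
\av{V_\tau}-\av{V_\tau}_N\le\theta\qquad\text{for every }\tau .
\end{equation}
By Proposition \ref{first}(2) and (\ref{moments}), $\frac m2\hat q-\frac m6\hat q^{\,1-1/m}\le\frac\kappa{N-1}\le\frac12$. Hence
\begin{equation}\label{qsmall}
\hat q\le\frac13+\frac1m\qquad\text{and}\qquad\hat q\le\max\Bigl\{\Bigl(\frac23\Bigr)^m,\ \frac{4\kappa}{m(N-1)}\Bigr\}.
\end{equation}

So $A/J$ has few generators over $\C[x_1]$, and dividing $G$ by a power of $x_1$ changes its colength little. We show that the division adds many symbols. They are counted, in characteristic $0$, by
$$\Gamma(\tau)=\liminf_{k\to\infty}\frac{N(r-1)!}{k^N}\,\ell(\cN_k/x_1^{\tau k}\cN_k),\qquad\cN_k=O_k/F_k .$$

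Let $\epsilon_0=1/(100\lambda)$. Take the random variables $u,u^\flat,\bb,\bc,\epsilon,\varsigma$ and the event $\Omega$ from Lemma \ref{coupling}, and put
$$\err(\tau)=2\,\E[V_\tau(\bb);\Omega^c]+2^{2-N}\av{V_\tau}.$$

\begin{proposition}\label{prop}
Let $\tau,\tau_1>0$, $\tau_2=2\tau+2\tau_1/\epsilon_0$ and $1<H<e^m$. Write $\Gamma_0=\Gamma(\tau)-\err(\tau)$. Then $p_g/\sigma_n-\alpha-\epsilon_0\tau\hat q\alpha'$ is at most each of
\begin{enumerate}
\item $-0.99\,\epsilon_0\,\Gamma_0$,
\item $2H\epsilon_0\bigl(\av{V_{\tau_2}}-\Gamma_0\bigr)-(1-H^{-\epsilon_0/3})\bigl(\av{V_{\tau_1}}-\err(\tau_1)\bigr)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Work in characteristic $p$, with $k=\epsilon_0\kappa p$ and $s=\tau k$. We omit terms that tend to $0$ with $1/p$.

Let $W_j=\gr_j(F_k:x_1^s)$ for $j\le k$. By Lemma \ref{strict}, $M^j\subset W_j\subset M^j:x_1^s$ and $\sum_j\ell(W_j/M^j)=\ell(\cN_k/x_1^s\cN_k)$. By semicontinuity, this length is at least its value in characteristic $0$.

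Let $\fc$ be the initial ideal of $W$ at $pu^\flat$, and $\fa=\fa_{pu^\flat}$. Thus $\fa\subset\fc\subset\fa:x_1^s$. Put $g=\ell(\fc/\fa)/(p|u^\flat|)^n$. The density of $u^\flat$ is proportional to $|u^\flat|^n$, so $\E g\ge\Gamma(\tau)$. Since $\ell(\fc/\fa)\le\ell(\tA/(\fa,x_1^s))$, we also have $0\le g\le V_\tau(\bb)/\varsigma$. Therefore $\E[g;\Omega]\ge\Gamma_0$.

Let $\fb$ be the initial ideal at $pu$ of the symbols of $G:x_1^{s+c}$, and put $Z=\ell(\tA/\fb)/(p|u|)^n$. The colengths of $G$ and $G:x_1^{s+c}$ differ by at most $(s+c)p^{N-1}q$. Hence
$$p_g/\sigma_n\le\epsilon_0\tau\hat q\alpha'+\E Z .$$
The module $G:x_1^{s+c}$ contains $F_k:x_1^s$ and is stable under $\nabla_2,\dots,\nabla_N$. So always $\fb\supset\fa_{pu}$ and $Z\le\phi(\hat u)$. On $\Omega$ we also have $\fb\supset\fc\cdot\fa_{p(u-u^\flat)}$, and Lemma \ref{BM} gives
$$Z\le\epsilon\,(\phi(\bb)-g)+(1-\epsilon)\,\phi(\bc).$$
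In expectations of convex functions we may replace $\hat u$ and $\bc$ by $\bb$, by Lemma \ref{coupling}. This gives (1).

For (2) put $s_1=\tau_1p|u|$ and write
$$\ell(\tA/\fb)=\ell(\tA/(\fb:x_1^{s_1}))+\ell(\tA/(\fb,x_1^{s_1})).$$
The first summand contributes at most $(\phi-V_{\tau_1})(\hat u)$ to $Z$. To bound the second on $\Omega$, apply Lemma \ref{BM} to $(\fc,x_1^{s_1})$ and $(\fa_{p(u-u^\flat)},x_1^{s_1})$. From $\fc:x_1^{s_1}\subset\fa:x_1^{s+s_1}$ we get
$$\ell(\tA/(\fc,x_1^{s_1}))\le\ell(\tA/(\fa,x_1^{s+s_1}))-\ell(\fc/\fa).$$
So the second summand contributes at most $(\epsilon a+(1-\epsilon)b)^n$, where
$$a^n=V_{\tau_2}(\bb)-g,\qquad b^n=V_{\tau_1/(1-\epsilon)}(\bc)\le V_{\tau_1}(\bc)/(1-\epsilon).$$
Convexity of the $n$-th power, with weights $\epsilon'=\epsilon H^{-1/m}$ and $1-\epsilon'$, gives
$$(\epsilon a+(1-\epsilon)b)^n\le H\epsilon a^n+\Bigl(\frac{1-\epsilon}{1-\epsilon'}\Bigr)^m(1-\epsilon)b^n\le H\epsilon a^n+H^{-\epsilon/2}V_{\tau_1}(\bc).$$
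Taking expectations as before proves (2).
\end{proof}

{\bf The case $\rho d\ge\lambda^3$.}
Take $\tau=800\lambda/N$. Then $m\tau/d\to0$, so $\av{V_\tau}\sim\tau\alpha'$ by (\ref{decay}), while $\theta=o(\tau\alpha')$. By (\ref{slack}) and Lemma \ref{conc}, $V_\tau/(\tau\alpha')\to1$ in $L^1(\mathsf P_0)$. Hence $\err(\tau)=o(\tau\alpha')$. Since $w(\cdot,0)\ge V_\tau/\tau$, also $w(\cdot,0)/\alpha'\to1$ in $L^1(\mathsf P_0)$.

\begin{lemma}\label{shallow}
In this case $\Gamma(\tau)\ge\bigl(\frac N{N+m}-o(1)\bigr)\tau\alpha'$.
\end{lemma}
\begin{proof}
Let $x_1^i\omega\in F_k$ with $i\le\tau k$, and let $P\in B'_j$ be the symbol of $\omega$ modulo $x_1$. Apply Lemma \ref{split} to the local ring of $Y$ at the generic point of an exceptional divisor of $Y'$. There $x_1$ is a generator of $\m\cO$ times an equation of $Y'$, and $\Pi(\omega)$ has no pole along $Y'$. Hence $\m^{\tau k}\mathcal Z^{k-j}P\subset\cE^j$ on $Y'$.

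Let $W_j\subset B'_j$ be defined by this last condition. Filtering by powers of $x_1$ gives $\ell(\cN_k/x_1^{\tau k}\cN_k)\ge\tau k\sum_{j\le k}\ell(B'_j/W_j)$. By (\ref{gauss}),
$$\m^{\tau k+c}\cdot W_j\cdot(M'^k:y_1^{k-j})\subset M'^{2j}.$$
Fix $\beta>0$ and let $j/k=1-\beta/N$ and $b=(k-j)/j$. Minkowski's inequality gives, for $u\in\Delta$,
$$2w(u,0)^{1/m}\le w_W(u)^{1/m}+w(u+(b,0,\dots,0),0)^{1/m}+2\tau(\nu/m!)^{1/m}.$$
The point $(u+(b,0,\dots,0))/(1+b)$ is uniformly distributed on a subset of $\Delta$ of measure $(1+b)^{1-r}\ge e^{-2\beta}$. By the $L^1$ convergence above, the mean of $w(u+(b,0,\dots,0),0)$ is $(1+o(1))(1+b)^m\alpha'$. Taking $L^m$ norms, we find
$$\av{w_W}\ge\alpha'\bigl(1-b-o(1/m)\bigr)^m=\alpha'\bigl(e^{-\beta m/N}-o(1)\bigr).$$
Finally, $\Gamma(\tau)\ge\tau\int_0^N(1-\beta/N)^{N-2}\av{w_W}\,d\beta$, and Fatou's lemma applies.
\end{proof}

We may assume that either $m\to\infty$ or $m\ge2$ is constant. In both cases (\ref{qsmall}) gives $0.99\frac N{N+m}-\hat q\ge0.15$ for large $N$. By Proposition \ref{prop}(1),
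$$p_g/\sigma_n\le\alpha-(0.15-o(1))\,\epsilon_0\tau\alpha'=\alpha-(1.2-o(1))\,\theta .$$
This contradicts (\ref{counter}).

\medskip
{\bf The case $\rho d<\lambda^3$.}
Now $n\ge N/\lambda^3$, so (\ref{qsmall}) gives $\hat q\le2/m$ and $q=o(\sigma_n\theta)$. Combining Proposition \ref{gap} with (\ref{counter}) and (\ref{half}), we get
$$\frac{3s}{4(s+5\rho)}-3e^{-\sqrt n}\le\frac{\mu'+o(\delta')}{\delta}\le\frac12+o(1).$$
So $s\le15\rho$, which forces $D\ge\sqrt n$. By Lemma \ref{Dbound}, this is possible only if $r\ge n$ and $\rho d/\lambda$ stays away from $0$. The same lemma gives $D\le e^{C\lambda^3}$, so the left side above is at least $e^{-\lambda^4}$. In summary,
\begin{equation}\label{range}
r\ge n,\qquad\liminf\rho d/\lambda>0,\qquad\delta\le2^m\delta' .
\end{equation}

Put $\tau^{(a)}=\lambda^a/N$ for fixed integers $a\ge1$. By (\ref{slack}) and Lemmas \ref{conc} and \ref{coupling}, for $\tau\le\tau^{(a)}$ we have
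$$\E[V_\tau(\bb);\Omega^c]\le2\Var\sqrt{V_\tau}+2\,\mathbb P(\Omega^c)\av{V_\tau}=O(\theta).$$
Thus $\err(\tau)=O(\theta)$, and also $\epsilon_0\tau\hat q\alpha'=o(\theta)$.

\begin{lemma}\label{deep}
$\Gamma(\tau^{(3a+8)})\ge(1-o(1))\av{V_{\tau^{(a)}}}-o(\theta)$.
\end{lemma}
\begin{proof}
Set
$$s=\tau^{(a)}k,\qquad t=\lambda k/n,\qquad b=\lambda^{-a-1}k/N,\qquad\vartheta=\lceil\lambda^{2a+1}\rceil .$$
We round $t$ and $b$ up to multiples of $j_0$. Note that $\vartheta b\ge s$. Cut the range of degrees between $(1-\lambda/N)k$ and $k$ into $O(\lambda^{a+2})$ intervals $(k'-b,k']$. By Lemma \ref{strict}, the corresponding subquotient of $\cN_k$ is $\mathcal W=O_{k'}/(O_{k'-b}+F_{k'})$.

Let $\mathcal U=\cD_{k'-t}O_t\supset F_{k'}$, and let $P\in\gr_j(F_{k'}+x_1^{\vartheta t}\mathcal U)$ with $k'-b<j\le k'$. Lemma \ref{split} shows that $z^{b+t}P\in(z^t,x_1^{\vartheta t})\cE^j$ over every valuation ring of $K$ containing $A$. Take a general $g\in\fz$. Then $g^{(b+t)/j_0}P$ is integral over $(g,x_1^{\vartheta j_0})^{t/j_0}M^j$.

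The bigraded Rees algebra of $(g,x_1^{\vartheta j_0})$ and $M$ becomes normal after inverting $g$. So its conductor contains a fixed power $g^{c'}$. Moreover $(g,x_1^{\vartheta j_0})^{t/j_0}\subset(g^{(t-b)/j_0},x_1^{s})$, and $g$ is a non-zero-divisor modulo $x_1^s$. It follows that
$$g^{\,c'+2b/j_0}P\in M^j+x_1^sB_j .$$

On the other hand, $\gr_j\mathcal U\supset M^{j-t}B_t$. For modules of finite length, the length of the cokernel of $x_1^{\vartheta t}$ can only drop on passing to a submodule. Apply this to the image of $\mathcal U$ in $\mathcal W$. We see that $\ell(\mathcal W/x_1^{\vartheta t}\mathcal W)$ is at least the sum over $j$ of
$$\ell\bigl(B_j/(M^j,x_1^s)\bigr)-s\,\ell\bigl(B'_j/(M'^j,g^{\,c'+2b/j_0})\bigr)-s\,\ell\bigl(B'_j/M'^{j-t}B'_t\bigr).$$

Divide by $j^{N-1}/(r-1)!$ and let $k\to\infty$. The first term is at least $\av{V_{\tau^{(a)}}}$. For the second, note that $\m^c\fz^i(M'^j:g^i)\subset M'^j$, as $g$ is general. So (\ref{colon}), (\ref{ez}) and (\ref{range}) bound it by $O(\tau^{(a)}\alpha'Nb/k)=o(\theta)$. The third is $O(\tau^{(a)}\alpha'(1-\lambda/n)^m)=o(\theta)$.

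It remains to add up the intervals. Let $s'=\tau^{(3a+8)}k$, and let $\mathcal K$ be the kernel of $x_1^{s'}$ on $\cN_k$. Thus $\ell(\mathcal K)=\ell(\cN_k/x_1^{s'}\cN_k)$. Over $\C[x_1]$, the module $\cN_k/\mathcal K$ has at most $\ell(\mathcal K)/s'$ generators, and so does each of its subquotients. Therefore
$$\sum_{\mathcal W}\ell(\mathcal W/x_1^{\vartheta t}\mathcal W)\le\ell(\mathcal K)\bigl(1+O(\lambda^{a+2}\vartheta t/s')\bigr)=(1+o(1))\,\ell(\mathcal K).$$
The degrees below $(1-\lambda/N)k$ account for a proportion at most $1/N$ of $\sum_{j\le k}j^{N-1}$. The lemma follows.
\end{proof}

Pass to a subsequence on which all the limits
$$\gamma_a=\lim\av{V_{\tau^{(a)}}}/(\lambda\theta)\in[0,\infty]$$
exist. They increase with $a$. Since $\tau^{(3)}\ge d/n$, (\ref{decay}) gives $\av{V_{\tau^{(3)}}}\ge\alpha'd/(2n)$. So $\gamma_3>0$ by (\ref{range}). We use Proposition \ref{prop} with $\tau=\tau^{(3a+8)}$ and $\tau_1=\tau^{(a)}$.

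If some $\gamma_a$ exceeds $200$, then part (1) gives $p_g/\sigma_n\le\alpha-1.9\,\theta$ for large $N$.

Otherwise $\gamma=\sup\gamma_a$ is finite and positive. Put $H=e^{1000/\gamma}$, and choose $a$ with $\gamma_a\ge\gamma/2$ and $H(\gamma-\gamma_a)\le1$. Then part (2) gives
$$\limsup\frac{p_g/\sigma_n-\alpha}{\theta}\le\frac{2H(\gamma-\gamma_a)}{100}-\frac{\gamma_a\log H}{300}\le\frac1{50}-\frac53 .$$
Both alternatives contradict (\ref{counter}). Theorem \ref{main} is proved.\qed

\section{Remarks regarding the remaining cases}

For the finitely many pairs $(n,r)$ not covered by Theorem \ref{main}, Proposition \ref{first} and (\ref{half}) still give $C_{n,r}\,p_g\le\mu+\mu'\le2\mu$. Our estimates lose powers of $\log N$, so an explicit $N_0$ extracted from them would be very large. Small pairs probably call for another argument.

The hypothesis $n\ge3$ enters decisively in (\ref{qsmall}), which says nothing when $m=1$. This agrees with the fact that $C_{2,r}\,p_g\le\mu$ fails for some homogeneous surface singularities \cite{KN2}.

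\section{Appendix: Convex functions on a simplex}

Let $U$ be uniform on $[0,1]$. The variables $3U(1-U)$ and $U$ have the same mean, and their distribution functions cross once. So the first is smaller in the convex order. Applying this to each coordinate, we get
\begin{equation}\label{cx}
\int_{[0,1]^r}\Psi(3\chi(u))\,du\le\int_{[0,1]^r}\Psi(u)\,du\qquad(\Psi\text{ convex}),
\end{equation}
where $\chi(u)=(u_i(1-u_i))_i$. Integration by parts gives $\int(2|u|-r)|u|^j=j\int|\chi(u)|\,|u|^{j-1}$. By H\"older's inequality and (\ref{cx}),
\begin{equation}\label{moments}
r/2\le\sigma_{j+1}/\sigma_j\le r/2+j/6 .
\end{equation}

Sort the coordinates of $u\in\Delta$ as $u_{(1)}\ge\dots\ge u_{(r)}\ge u_{(r+1)}=0$. Put $t_i=i(u_{(i)}-u_{(i+1)})$ and $\Sigma_j=t_1+\dots+t_j$. Under $\mathsf P_0$, the vector $\Sigma$ is uniform on the lattice $0\le\Sigma_1\le\dots\le\Sigma_{r-1}\le1$.

The sum of the $j$ largest coordinates is $\sum_it_i\min\{1,j/i\}$, an increasing affine function of $\Sigma$. Hence $\Sigma(u)\le\Sigma(u')$ implies that $u$ is majorized by $u'$, written $u\prec u'$. Symmetric convex functions increase under majorization.

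\begin{lemma}\label{jensen}
As $j$ grows, the law of $\Sigma$ under $\mathsf P_j$ decreases stochastically. If $\Psi$ is convex, then $\av\Psi_j$ decreases with $j$. Moreover, the mean of $\Psi$ for any density that is a decreasing function of $\max u_i$ is at most $\av\Psi$.
\end{lemma}
\begin{proof}
Since $\max u_i$ is an increasing affine function of $\Sigma$, the density of $\mathsf P_j$ is log-supermodular. So the FKG inequality \cite{KR} holds for it: increasing functions of $\Sigma$ are positively correlated. Multiplying the density by a decreasing function therefore lowers the mean of every increasing function. This applies to the symmetrization of $\Psi$.
\end{proof}

\begin{lemma}\label{conc}
If $\sqrt\Psi$ is convex on $\Delta$, then its variance under $\mathsf P_0$ satisfies
$$\Var\sqrt\Psi\le4(\av\Psi-\av\Psi_N)+\varepsilon\av\Psi .$$
Here $\varepsilon\le3/r$ depends only on $(n,r)$, and $\varepsilon\to0$ as $N\to\infty$.
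\end{lemma}
\begin{proof}
The function $h(x)=|x|\sqrt{\Psi(\hat x)}$ is convex on the orthant. Let $Z_i$ be independent exponential variables of mean $1/2$. Obtain $Z^*$ from $Z$ by replacing each coordinate by $1/2$, independently, with probability $1/4$.

Then $U$ is smaller than $Z_i^*$ in the convex order. Indeed, the required inequalities are $t^2/2\le\frac34(t-\frac12+\frac12e^{-2t})$ on $[0,\frac12]$ and $(1-t)^2/2\le\frac38e^{-2t}$ on $[\frac12,1]$.

By Jensen's inequality, $h(Z^*)$ is at most the conditional mean of $h(Z)$ given the retained coordinates. The orthogonal (Hoeffding) decomposition of $h(Z)$ now gives
$$\sigma_2\av\Psi_{r+2}\le\E h(Z^*)^2\le\tfrac14(\E h(Z))^2+\tfrac34\E h(Z)^2=\tfrac{r^2}{16}\av{\sqrt\Psi}^2+\tfrac{3(r^2+r)}{16}\av\Psi .$$
As $\sigma_2\ge r^2/4$ and $\av\Psi_N\le\av\Psi_{r+2}$, the claim holds with $\varepsilon=3/r$.

Now fix $r$ and let $N\to\infty$. The density of $\mathsf P_N$ tends to $0$ uniformly away from the barycenter $o$. Near $o$, nonnegative convex functions of mean $1$ are uniformly Lipschitz. So $\av\Psi_N=\Psi(o)+o(1)\av\Psi$, while $\av{\sqrt\Psi}^2\ge\Psi(o)$.
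\end{proof}

\begin{lemma}\label{coupling}
Let $\epsilon_0=1/(100\lambda)$. There are random variables $u\in[0,1]^r$ with density $|u|^n/\sigma_n$, $\bb\in\Delta$ uniform, and an independent $\varsigma\in[0,1]$ with density $N\varsigma^{N-1}$, with the following properties. Their joint law is invariant under permutations of the coordinates, and $\hat u\prec\bb$. Put
$$u^\flat=\epsilon_0\kappa\varsigma\,\bb,\qquad\epsilon=|u^\flat|/|u|,\qquad\hat u=\epsilon\bb+(1-\epsilon)\bc .$$
Let $\Omega$ be the event that $\varsigma\ge\frac12$, $|\epsilon/\epsilon_0-1|\le0.01$, $u^\flat\le0.07u$ coordinatewise, and $\bc\prec\bb$. Then $\mathbb P(\Omega^c)=O(N^{-1/2}+r^{-1})$, and $\mathbb P(\Omega^c)\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Let $t_i$ be the parameters of $\bb$; they are normalized independent exponential variables. Let $u^0\in\Delta$ have parameters proportional to $it_i$. Its sorted coordinates have the law given by $\mathsf P_r$, and $\Sigma(u^0)\le\Sigma(\bb)$.

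By Lemma \ref{jensen} and Strassen's theorem, we can choose $\hat u$ of law $\mathsf P_N$ with $\Sigma(\hat u)\le\Sigma(u^0)$. We order the coordinates of all three vectors by the same random permutation, and draw $|u|$ from its conditional law.

We have
$$\E\bigl[|u|/\kappa+\kappa/|u|-2\bigr]=\frac{\sigma_{n+1}}{\sigma_n\kappa}-1\le\min\Bigl\{\frac n{3r},\frac1n\Bigr\}.$$
The first bound follows from (\ref{moments}). The second holds because a sum of independent uniform variables has a log-concave density, so that $\sigma_j/j!$ is log-concave in $j$. Thus the conditions on $\varsigma$ and $\epsilon$ fail with probability $O(N^{-1/2})$.

If $r$ is fixed, then $\hat u$ and $\bc$ tend to the barycenter in probability, and we are done. For large $r$, each estimate below holds outside an event of probability $O(1/r)$.

First, $\bb_{(1)}\le2\log r/r$ and $\sum_{i>r/2}t_i\ge1/3$. Since $\hat u_{(j)}\ge\frac1r\sum_{i\ge j}t_i$ and $\bb_{(j)}=\sum_{i\ge j}t_i/i$, we get $\bb\le6\log r\cdot\hat u$. Hence $u^\flat\le0.07u$ and $0.93\hat u\le\bc\le1.01\hat u$.

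Next, $\sum it_i$ lies between $0.49r$ and $0.51r$, and $u^0_{(j)}=\sum_{i\ge j}t_i/\sum_iit_i$. So $u^0_{(j)}\ge1.17\,\bb_{(j)}$ for $j\ge0.6r$. As $\hat u\prec u^0$, the sum of the $j$ smallest coordinates of $\bc$ is at least that of $\bb$ for all $j\le0.4r$.

Finally, consider the sums of the $xr$ largest coordinates of $u^0$ and $\bb$. By the law of large numbers, they are uniformly within $10^{-3}$ of $x(2-x)$ and $x(1-\log x)$. On $[0.1,0.6]$ the second function is at least $1.07$ times the first. For $x\le0.1$ the first sum is at most $2.1x$, and the second is at least $3x$ by concavity. Hence $\bc\prec\bb$.
\end{proof}

\end{document}
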